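# Capillary water waves with a moving contact line: all contact angles, three dimensions, and global existence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study potential flow of an ideal incompressible liquid in a vessel, with surface tension and a dynamic contact angle. We prove local well-posedness in dimensions two and three for all contact angles in $(0,\pi)$, with no smallness assumption. We then prove that friction at the contact line alone gives global existence and exponential convergence to rest near a stable equilibrium, under a geometric condition and the absence of undamped linear modes. We verify these conditions for vessels realizing every Young angle, and for upright circular tanks at all but countably many Young angles.

## 1. Introduction

### 1.1 The problem

Let $d\in\{2,3\}$. The vessel is an open set $\mathcal C\subset\mathbb R^d$ with smooth boundary, and $G$ is a smooth potential, such as $\mathrm g x_d$. The liquid fills a bounded connected set $\Omega(t)\subset\mathcal C$. Its free surface $S(t)$ meets the wall along the nonempty contact line $\Sigma(t)$, at an angle $\theta\in(0,\pi)$ measured in the liquid. The wetted wall is $W(t)$. With unit density and surface tension, the equations are

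$$
\begin{cases}
\Delta\phi=0 \text{ in }\Omega(t),\qquad \partial_n\phi=0\text{ on }W(t),\\
\partial_n\phi=\text{normal velocity of }S(t),\\
\phi_t+\tfrac12|\nabla\phi|^2+G+\kappa=\text{const}(t)\ \text{ on }S(t),\\
\text{advancing normal speed of }\Sigma(t)\text{ in the wall}=\Upsilon(\theta).
\end{cases}\tag{1}
$$

Here $\kappa$ is the sum of the principal curvatures, $\Upsilon$ is smooth, and $\Upsilon'>0$. The law of Ren and E [17], used in [12, 15, 16], is $\Upsilon=(\cos\theta_s-\cos\theta)/\beta$, where $\theta_s$ is the Young angle.

### 1.2 Previous results

For $d=2$, Ming and Wang proved local well-posedness for angles below $\pi/16$ [15], and then below $\pi/2$ [16]. Huang, Li and Wang [12] extended the acute-angle result to compressible flow, under a sign condition on the acceleration of the contact points. Without surface tension, de Poyferré [18] proved a priori estimates for small angles, and Alazard, Burq and Zuily [2] treated right angles at flat vertical walls by reflection.

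For viscous liquids, Guo and Tice [8] proved decay estimates in two dimensions, and global solutions were constructed in [9]. In three dimensions, Guo, Tice and Yang [10] recently proved a priori decay estimates, leaving the construction of solutions open.

For inviscid liquids, Hocking [11] studied linear contact-line damping. Alazard [1] and Ding and Zhao [6] proved nonlinear decay under an external pressure feedback, conditional on the persistence of a small regular solution.

I know of no previous existence theorem for (1) with $d=3$ or with obtuse angles, and of no global existence theorem. This paper provides all three. It does not treat compressibility or vorticity.

### 1.3 Setting

Fix a smooth configuration $\Omega,S,W,\Sigma$. Let $\nu$ be the outward conormal of $S$, and $\partial_\tau$ the arclength derivative on $\Sigma$. If $d=2$, then $\Sigma$ is finite, $\partial_\tau=0$, and all the spaces $H^s(\Sigma)$ coincide.

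Flow $S$ along a vector field transversal to $S$ and tangent to the wall, and parametrize the flow lines by volume. This gives coordinates $(x,z)\in S\times(-\delta,\delta)$ in which the liquid is $\{z<0\}$, the wall is $\Sigma\times(-\delta,\delta)$, and the volume form is $dS\,dz$. Put $\mu=\partial_z$.

A function $\eta$ with $\|\eta\|_\infty<\delta/4$ defines a surface $S_\eta=\{z=\eta(x)\}$ and a domain $\Omega_\eta$. Every configuration of class $H^{5/2}$ has this form over a nearby smooth configuration of equal volume, so that $\int_S\eta=0$.

Write $\mathring H^s$ for the mean-zero functions in $H^s(S)$, and $\langle\cdot,\cdot\rangle$ for the $L^2(S)$ pairing. Set

$$
\begin{gathered}
X=\mathring H^{5/2},\qquad V=\mathring H^1,\qquad V_1=\{u\in V:u|_\Sigma\in H^1(\Sigma)\},\\
H^*=H^{1/2}(S)/\mathbb R,\qquad H=(H^*)',\qquad \mathbb X=X\times V_1\times H,\qquad Y=H^*\times H^1(\Sigma).
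\end{gathered}
$$

The norm of $\mathbb X$ is denoted $|\cdot|$. For a function $w(t)$, put $J_w=(w,w_t,w_{tt})$. Section 3 shows that (1) is an equation $\mathcal F(J_\eta)=0$, where $\mathcal F$ is a smooth map from $\{J\in\mathbb X:\|\eta\|_\infty<\delta/4\}$ to $Y$.

A **solution** on $[0,T]$ is a function $\eta$ with $J=J_\eta\in H^2(0,T;\mathbb X)$ and $\mathcal F(J)=0$. In particular $\eta\in C^1([0,T];H^{5/2})$. We will see that the velocity then belongs to $H^1$ and is Hölder continuous up to the contact line.

A **compatible datum** is a tuple $(\eta_0,\dots,\eta_4)$ such that $J_i=(\eta_i,\eta_{i+1},\eta_{i+2})\in\mathbb X$ for $i=0,1,2$, and

$$\mathcal F(J_0+tJ_1+\tfrac12t^2J_2)=O(t^3).\tag{2}$$

The interior part of (2) determines $\eta_2,\eta_3,\eta_4$ from the physical data $(\eta_0,\eta_1)$. The boundary part gives the usual compatibility conditions. The time derivatives of any solution form a compatible datum at almost every time.

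### 1.4 Results

**Theorem A (local well-posedness).** *For every compatible datum there is a solution on some interval $[0,T]$ with $\partial_t^i\eta(0)=\eta_i$ for $i\le3$. Solutions are uniquely determined by $(\eta_0,\eta_1)$.*

*The time $T$ is uniform when $J_0$ lies in a small ball and $r=|J_1|+|J_2|$ is bounded. For such data,*

$$\|J''\|_{L^2(0,T;\mathbb X)}+\operatorname*{ess\,sup}_{[0,T]}\big(\|\partial_t^3\eta\|_V+\|\partial_t^4\eta\|_H\big)\le Cr,\tag{3}$$

*and $J\in H^1(0,T;\mathbb X)$ is a Lipschitz function of $(J_0,J_1)$.*

Now let the reference configuration be an equilibrium: $\kappa+G$ is constant on $S$, and $\theta\equiv\theta_s$ with $\Upsilon(\theta_s)=0$. Let $k_0$ be the second variation of the potential energy

$$|S_\eta|-\cos\theta_s|W_\eta|+\int_{\Omega_\eta}G.$$

Let $M_0:H\to H^*$ be the Neumann-to-Dirichlet map on $S$, with zero flux through $W$. We use three hypotheses.

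* **(H1) Strict stability.** The form $k_0$ is coercive on $V$.
* **(H2) Geometry.** There is a smooth tangent field $Z$ on $S$ with $\xi\cdot\nabla_\xi Z\ge|\xi|^2$ for all tangent vectors $\xi$, and $Z\cdot\nu>0$ on $\Sigma$.
* **(H3) No undamped mode.** If $u\in V$ vanishes on $\Sigma$ and $k_0(u,h)=\omega^2\langle M_0u,h\rangle$ for some real $\omega$ and all $h\in V$, then $u=0$.

Hypothesis (H2) is automatic when $d=2$ and $S$ is an arc. Hypothesis (H3) excludes sloshing modes with $u=\partial_\nu u=0$ on $\Sigma$. It is necessary for the decay of the linearized flow.

**Theorem B (global existence and decay).** *Assume (H1)–(H3). There are $\varepsilon_0,\gamma_0,C>0$ such that every compatible datum with $\varepsilon=|J_0|+|J_1|+|J_2|\le\varepsilon_0$ has a global solution, and*

$$\|\eta(t)\|_{H^{5/2}}+\|\eta_t(t)\|_{H^{5/2}}+\|\nabla\phi(t)\|_{H^1\cap L^\infty(\Omega(t))}\le C\varepsilon e^{-\gamma_0t}.$$

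*The small compatible data form a smooth manifold, parametrized by arbitrary small $(\eta_3,\eta_4)\in V_1\times H$.*

**Theorem C (vessels to which Theorem B applies).** *Let $G=\mathrm gx_d$.*

*(a) Let $\mathrm g\ge0$. Suppose the equilibrium satisfies $S\subset\{x_d=0\}$, $x\cdot\nu>0$ on $\Sigma$, and $x\cdot n\ge0$ on $W$. Then (H2) and (H3) hold. If the wall near $\Sigma$ consists of straight segments perpendicular to $\Sigma$, then (H1) holds as well. Conical walls give such examples for every $\theta_s\in(0,\pi)$.*

*(b) Let $\mathrm g>0$. Suppose $\mathcal C$ is convex, bounded below, and equal to $\mathcal D\times(0,\infty)$ above height zero, where $\mathcal D$ is an interval or a disc. Fix a mean liquid level greater than the radius of $\mathcal D$. Then the capillary meniscus satisfies (H1)–(H3) for all but at most countably many $\theta_s\in(0,\pi)$.*

### 1.5 Method

At an obtuse angle, harmonic functions have singularities $r^{\pi/\theta}$, so no Lipschitz bound on the velocity is available. We use instead that the velocity is a multiplier of $H^1$. The symmetries of Lagrange's equations then give the energy estimate.

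In three dimensions, the linearized contact law contains a tangential derivative that the energy does not control. We recover it by viewing the contact law as a parabolic equation on $\Sigma$. Linear decay comes from a Rellich identity whose wall term has a favorable sign.

The Lagrangian viewpoint follows Beyer and Günther [4]. Commuting only with time derivatives follows [5, 8]. Multiplier methods for water waves appear in [1]. Combining decay of a low norm with boundedness of a high norm is the familiar two-tier scheme, used for viscous surface waves by Guo and Tice.

## 2. The Neumann problem at a convex edge

Let $O$ be a Lipschitz domain and $0<\alpha\le1/4$. Define $\mathcal M^\alpha(O)$ by the norm

$$\|v\|_{\mathcal M^\alpha}^2=\|v\|_{H^1}^2+\sup_{x\in\overline O,\ r\le1}r^{2-d-2\alpha}\int_{O\cap B_r(x)}|\nabla v|^2 .$$

Hölder's inequality and Morrey's theorem give $H^1\cap W^{1,4}\subset\mathcal M^\alpha\subset C^\alpha$. If a measure $\sigma$ satisfies $\sigma(B_r)\le r^{d-2+2\alpha}$ for $r\le1$, then $\int w^2d\sigma\le C\|w\|_{H^1}^2$ [14, §1.4]. Consequently

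$$\|vw\|_{H^1}\le C\|v\|_{\mathcal M^\alpha}\|w\|_{H^1},\qquad \|vw\|_{\mathcal M^\alpha}\le C\|v\|_{\mathcal M^\alpha}\|w\|_{\mathcal M^\alpha}.\tag{4}$$

We use two more standard facts.

* **Gaffney's inequality** [3, Theorem 2.17]. On a bounded convex domain, an $L^2$ field $w$ with divergence and curl in $L^2$ and $w\cdot n=0$ belongs to $H^1$. Moreover $\|\nabla w\|_2^2\le\|\operatorname{div}w\|_2^2+\|\operatorname{curl}w\|_2^2$.
* **Bogovskii's operator.** On a bounded Lipschitz domain, the divergence has a right inverse that is bounded from mean-zero $L^p$ functions to $W_0^{1,p}$, for $1<p<\infty$.

Let $K$ be a sector of angle $\theta<\pi$, multiplied by $\mathbb R$ if $d=3$. Put $\alpha_0=\min(1,\pi/\theta-1)$. We also allow $K$ to be a half-space or $\mathbb R^d$, with $\alpha_0=1$. Let $\Pi$ be the $L^2$ projection onto the closure of $\nabla C_c^\infty(\overline K)$.

**Lemma 1.** *The operator $\Pi$ is bounded on $H^1(K)$, and on $\mathcal M^\alpha(K)$ if $\alpha<\alpha_0$.*

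*Proof.* The field $\Pi F-F$ has zero divergence and zero normal trace, and its curl is $-\operatorname{curl}F$. Apply Gaffney's inequality with cutoffs tending to $1$. This gives $\|\nabla\Pi F\|_2\le C\|\nabla F\|_2$.

Write $K_r=K\cap B_r(x)$. We claim that a harmonic function $h\in H^2(K_R)$ with zero Neumann data on $\partial K$ satisfies

$$\int_{K_r}|\nabla^2h|^2\le C(r/R)^{d-2+2\alpha_0}\int_{K_R}|\nabla^2h|^2,\qquad r\le R.\tag{5}$$

First let $x$ lie on the edge and $r\le R/2$. Expand $h$ in homogeneous Neumann harmonics. Their gradients are orthogonal on every $K_r$. Their degrees are $i\pi/\theta+j$ with integers $i,j\ge0$, where $j=0$ if $d=2$. Thus the part $l$ of degree less than $1+\alpha_0$ is affine, with gradient parallel to the edge. Orthogonality gives

$$\int_{K_{2r}}|\nabla(h-l)|^2\le(2r/R)^{d+2\alpha_0}\int_{K_R}|\nabla(h-l)|^2 .$$

Each of the two normal components of $\nabla(h-l)$ vanishes on a face, and the component along the edge has mean zero. By Poincaré's inequality, the last integral is at most $CR^2\int_{K_R}|\nabla^2h|^2$. Gaffney's inequality for a cutoff of $\nabla(h-l)$ now gives (5).

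Next let $x$ be at distance $r_0$ from the edge. For radii below a small multiple of $r_0$, the ball meets at most one face, and even reflection gives (5) with exponent $d$. For radii above a large multiple of $r_0$, compare with balls centered on the edge. Combining the two ranges proves (5).

Now let $F\in\mathcal M^\alpha$, and let $\bar F$ be its mean on $K_{2R}$. Put $F_1=\chi(F-\bar F)$, where $\chi$ is a cutoff supported in $B_{2R}$ and equal to $1$ on $B_R$. Then $\|\nabla F_1\|_2^2\le CR^{d-2+2\alpha}\|F\|_{\mathcal M^\alpha}^2$. On $K_R$, the field $\Pi F-\Pi F_1-\bar F$ is the gradient of a function to which (5) applies. Hence $I(r)=\int_{K_r}|\nabla\Pi F|^2$ satisfies

$$I(r)\le C(r/R)^{d-2+2\alpha_0}I(R)+CR^{d-2+2\alpha}\|F\|_{\mathcal M^\alpha}^2 .$$

Iterating with a small fixed ratio $r/R$ gives $I(r)\le Cr^{d-2+2\alpha}\|F\|^2_{\mathcal M^\alpha}$. ∎

**Lemma 2.** *Let $\mathsf A\in W^{1,4}(\Omega)$ be symmetric and uniformly positive. Define $\varphi\in H^1(\Omega)/\mathbb R$ by*

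$$\int_\Omega\mathsf A\nabla\varphi\cdot\nabla\psi=\int_\Omega F\cdot\nabla\psi\qquad\text{for all }\psi\in H^1(\Omega).$$

*Then $F\mapsto\nabla\varphi$ is bounded on $H^1(\Omega)$, and on $\mathcal M^\alpha(\Omega)$ for some $\alpha>0$.*

*Proof.* Near a point of $\overline\Omega$, straighten the boundary. After a linear change of variables and multiplication of the equation by a constant, $\mathsf A=I$ at that point, and the domain is locally one of the sets $K$. The resulting angles depend continuously on the point of $\Sigma$, so one exponent $\alpha$ works everywhere.

Let $\chi_r$ be a cutoff at scale $r$, and put $\mathsf B=\chi_r(\mathsf A-I)$. Since $4>d$, we have $\|\mathsf B\|_{W^{1,4}}\to0$ as $r\to0$. By (4) and Lemma 1, for small $r$ the operator $I+\Pi\mathsf B$ is invertible on $L^2$, $H^1$ and $\mathcal M^\alpha$.

Take a cutoff $\chi$ supported where $\chi_r=1$. Then

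$$(I+\Pi\mathsf B)\nabla(\chi\varphi)=\Pi\big(\chi F+\varphi\mathsf A\nabla\chi+F_0\big),$$

where $F_0$ is the Bogovskii solution of $\operatorname{div}F_0=(\mathsf A\nabla\varphi-F)\cdot\nabla\chi$. This source has mean zero, as one sees by testing with $\chi$.

If $F\in H^1$, the field in parentheses is in $H^1$. A finite covering then gives $\varphi\in H^2(\Omega)$. If $F\in\mathcal M^\alpha$, this $H^2$ bound puts $\varphi\mathsf A\nabla\chi$ and $F_0$ in $W^{1,4}$. The same identity then gives $\nabla\varphi\in\mathcal M^\alpha$. ∎

## 3. Structure of the equation

### 3.1 Kinetic terms

Let $\mathcal U=\{\eta\in H^{9/4}(S):\|\eta\|_\infty<\delta/4\}$. Functions on $S_\eta$ are regarded as functions of $x\in S$. For $f\in H$, define $\phi_f$ and $M(\eta)$ by

$$\int_{\Omega_\eta}\nabla\phi_f\cdot\nabla\psi=\langle f,\psi|_{S_\eta}\rangle\quad\text{for all }\psi\in H^1,\qquad M(\eta)f=\phi_f|_{S_\eta}.$$

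The operator $M(\eta):H\to H^*$ is symmetric and coercive. Put

$$Q(\eta)(f,g)=\big(f\,\mu\cdot\nabla\phi_g+g\,\mu\cdot\nabla\phi_f-\nabla\phi_f\cdot\nabla\phi_g\big)\big|_{S_\eta}.$$

**Proposition 3.** *The following depend smoothly on $\eta\in\mathcal U$:*

1. *the operator $M(\eta):H\to H^*$;*
2. *the bilinear map $Q(\eta):V\times V\to H^{1/2}(S)$;*
3. *a bilinear map $R(\eta):V\times V\to H^*$ satisfying $\langle R(h,f),g\rangle=\langle h,Q(f,g)\rangle$.*

*Moreover, for $h\in H^{9/4}$ and $f,g\in V$,*

$$\langle M'(\eta)[h]f,g\rangle=\langle h,Q(\eta)(f,g)\rangle.\tag{6}$$

*Proof.* Work near a fixed $\eta_*\in\mathcal U$. Choose a linear extension $E:H^s(S)\to H^{s+1/2}(\Omega)$, for $1/2\le s\le5/2$, supported in $\{z>-\delta\}$ and satisfying $|\partial_zE\eta_*|<1$. One can take $E\eta=\chi(z)\tilde\eta(x,\epsilon z)$, where $\tilde\eta$ is a standard extension, $|\chi'|\le2/\delta$, and $\epsilon$ is small.

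The map $\Phi(x,z)=(x,z+E\eta)$, extended by the identity, is a $C^1$ diffeomorphism $\Omega\to\Omega_\eta$. The matrix $\mathsf A=(\det D\Phi)D\Phi^{-1}D\Phi^{-T}$ depends smoothly on $\eta$ in $H^{7/4}\subset W^{1,4}$. Assertion 1 follows from the Lax–Milgram theorem.

We can write $\langle f,\psi\rangle=\int_\Omega F\cdot\nabla\psi$, where $F$ is $(Ef)\mu$ plus a Bogovskii correction removing its divergence. The map $f\mapsto F$ is bounded from $\mathring H^{1/2}$ to $H^1$, and from $\mathring H^{5/4}$ to $W^{1,4}$. Put $v_f=(\nabla\phi_f)\circ\Phi$. Lemma 2 and a Neumann series in $\mathsf A-\mathsf A(\eta_*)$ show that

$$f\mapsto v_f\ \text{ is smooth in }\eta\text{ as a map }\ \mathring H^{1/2}\to H^1\ \text{ and }\ \mathring H^{5/4}\to\mathcal M^\alpha.\tag{7}$$

By (4) and the trace theorem, $Q$ is smooth as an $H^{1/2}$-valued bilinear map on $\mathring H^{5/4}\times\mathring H^{1/2}$ and on $\mathring H^{1/2}\times\mathring H^{5/4}$. Bilinear interpolation gives the same on $\mathring H^{7/8}\times\mathring H^{7/8}$. This proves assertion 2.

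Let $\xi=\Phi'[h]\circ\Phi^{-1}$. This field is tangent to the wall and equals $h\mu$ on $S_\eta$. Differentiating the pulled-back Neumann problem gives

$$\langle M'[h]f,g\rangle=\int_{\Omega_\eta}(D\xi+D\xi^T-\operatorname{div}\xi)\nabla\phi_f\cdot\nabla\phi_g .$$

The potentials are harmonic and belong to $H^2$. The integrand is therefore the divergence of

$$(\xi\cdot\nabla\phi_f)\nabla\phi_g+(\xi\cdot\nabla\phi_g)\nabla\phi_f-(\nabla\phi_f\cdot\nabla\phi_g)\xi.$$

Since $\mu\cdot n\,dS_\eta=dS$ and $\partial_n\phi_f\,dS_\eta=f\,dS$, we obtain (6).

It remains to construct $R$. Let $U_f$ be the $x$-component of $v_f$. It is tangent to $\Sigma$ on the wall. Since $\nabla\phi_f-f\mu$ is tangent to $S_\eta$,

$$Q(f,g)=g\,\mu\cdot\nabla\phi_f-U_f\cdot\nabla_x(Mg).$$

Put $\Xi=(Eh)U_f$. By (4), (7) and interpolation, $(h,f)\mapsto\Xi$ is a smooth family of bounded bilinear maps $V\times V\to H^1$. For $\psi\in H^2(\Omega)$, integration by parts with $\Xi\cdot\nu=0$ gives

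$$\int_ShU_f\cdot\nabla_x\psi=\int_{-\delta}^0\!\int_S\big(\partial_z\Xi\cdot\nabla_x\psi-\operatorname{div}_x\Xi\ \partial_z\psi\big).$$

The right side is bounded by $C\|\Xi\|_{H^1}\|\nabla\psi\|_2$. So the left side defines an element $\sigma(h,f)\in H$, smoothly in $\eta$. Take $R(h,f)=h\,\mu\cdot\nabla\phi_f-M\sigma(h,f)$. ∎

### 3.2 The map $\mathcal F$

Up to a constant, write $|S_\eta|+\int_{\Omega_\eta}G=\int_S\ell(x,\eta,\nabla\eta)$. The function $\ell(x,z,p)$ is smooth and $\ell_{pp}>0$. Let $j(x,z)$ be the area density of the wall. The first variation formula gives

$$\mathcal K(\eta):=-\operatorname{div}\ell_p+\ell_z=(\kappa+G)|_{S_\eta},\qquad \ell_p\cdot\nu=j\cos\theta\ \text{ on }\Sigma.\tag{8}$$

The speed of the contact line is $\eta_t/m$, for a smooth positive function $m(x,\eta,\partial_\tau\eta)$. Put $\mathcal B(\eta)=-m\Upsilon(\theta)$. Since $H^{3/2}(S)$ and $H^1(\Sigma)$ are algebras, the maps $\mathcal K:X\to H^{1/2}$ and $\mathcal B:X\to H^1(\Sigma)$ are smooth where defined.

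The first two lines of (1) say that $\phi=\phi_{\eta_t}$. By the chain rule, which is justified by (7),

$$\partial_t(M\eta_t)-\tfrac12Q(\eta_t,\eta_t)=\big(\phi_t+\tfrac12|\nabla\phi|^2\big)\big|_{S_\eta}.$$

Thus (1) is equivalent to $\mathcal F(J_\eta)=0$, where

$$\mathcal F(J_\eta)=\Big(M\eta_{tt}+R(\eta_t,\eta_t)-\tfrac12Q(\eta_t,\eta_t)+\mathcal K(\eta),\ \ \eta_t|_\Sigma+\mathcal B(\eta)\Big).$$

This map is smooth by Proposition 3. The asserted regularity of the velocity follows from (7).

### 3.3 Linearization

Let $J=J_\eta\in H^2(0,T;\mathbb X)$, where $\eta$ need not be a solution. Call $w$ **strong** if $J_w\in L^2(0,T;\mathbb X)$, and set $Lw=\mathcal F'(J)J_w$. Linearizing $\partial_t(M\eta_t)-\frac12Q(\eta_t,\eta_t)$ gives, first for smooth $w$ and then by density,

$$Lw=\big((Mw_t)_t+\Gamma w_t+\dot Pw+Aw,\ \ w_t+\mathcal B'w\big).\tag{9}$$

Here dots denote time derivatives, and

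$$P=R(\cdot,\eta_t),\qquad \Gamma=P-Q(\eta_t,\cdot),\qquad A=\mathcal K'+D,\qquad Dw=-\tfrac12Q'[w](\eta_t,\eta_t).$$

The operators $P$ and $\Gamma$ map $V$ to $H^*$. By Proposition 3, $\Gamma$ is antisymmetric.

The operator $D$ maps $H^{9/4}$ to $H^{1/2}$. By (6), $\langle Dw,h\rangle=-\frac12\langle M''[w,h]\eta_t,\eta_t\rangle$ is symmetric. This form is therefore bounded on both $H^{9/4}\times(H^{1/2})'$ and $(H^{1/2})'\times H^{9/4}$. Since $[H^{9/4},(H^{1/2})']_{1/2}=H^{7/8}$ [13, Chapter 1, §12], it is bounded on $H^{7/8}\times H^{7/8}$, smoothly in $(\eta,\eta_t)\in X\times V$.

Differentiating (8) gives

$$\mathcal K'w=-\operatorname{div}(a\nabla w)+qw,\qquad b\,\mathcal B'w=a\nabla w\cdot\nu+c\,\partial_\tau w+q_\Sigma w.$$

Here $a=\ell_{pp}\in H^{3/2}$, $q\in H^{1/2}$, and $b,c,q_\Sigma\in H^1(\Sigma)$ are smooth functions of $\eta\in X$. We have $b=j\sin\theta/(m\Upsilon'(\theta))>0$. The coefficient $c$ comes from differentiating $m$, so it contains the factor $\Upsilon(\theta)$.

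Define the symmetric form

$$k(w,h)=\int_S(a\nabla w\cdot\nabla h+qwh)+\langle Dw,h\rangle+\int_\Sigma q_\Sigma wh .$$

All terms except the principal one are bounded on $H^{7/8}$. Hence $k$ becomes coercive on $V$ after adding a large multiple of either $\|w\|_{L^2}^2$ or $\|w\|_H^2$.

If $Lw=(f,g)$, Green's formula gives, for all $h\in V$,

$$\langle(Mw_t)_t+\Gamma w_t+\dot Pw,h\rangle+k(w,h)+\int_\Sigma(bw_t+c\,\partial_\tau w)h=\langle f,h\rangle+\int_\Sigma bgh.\tag{10}$$

## 4. The linear problem

In this section $J(t)$ lies in a sufficiently small ball $\mathcal O$ around a fixed $J_*\in\mathbb X$, and $|J'(t)|\le\rho$. Constants depend only on $\mathcal O$ and $\rho$. Put

$$N_0(w)=\|w\|_V+\|w_t\|_H,\quad N_1(w)=N_0(w)+N_0(w_t),\quad \mathcal E(w)=\tfrac12\langle Mw_t,w_t\rangle+\tfrac12k(w,w).$$

Also put $Y_0=H^*\times L^2(\Sigma)$ and $\mathcal Z=L^2(0,T;Y)\cap H^1(0,T;Y_0)$.

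### 4.1 Energy inequalities

Let $w$ be strong, and take $h=w_t$ in (10). The term containing $\Gamma$ vanishes. The quantities $\dot M,\dot P,\dot k$ are $O(|J'|)$. The positive term $\int_\Sigma bw_t^2$ absorbs the other occurrences of $w_t|_\Sigma$. Therefore

$$\frac d{dt}\mathcal E(w)\le C\Big(|J'|N_0(w)^2+\|Lw\|_{Y_0}N_0(w)+\|Lw\|_{Y_0}^2+\|c\|_\infty^2\|w\|_{H^1(\Sigma)}^2\Big).\tag{11}$$

If also $Lw\in\mathcal Z$, then **(11) holds for $w_t$**, in the sense of distributions, with $Lw_t$ defined by

$$Lw_t=(Lw)_t-\mathcal F''(J)[J',J_w].\tag{12}$$

To see this, apply (11) to the backward difference quotient $w^h$. It satisfies $Lw^h=(Lw)^h-(\mathcal F'(J))^hJ_w(\cdot-h)$. As $h\to0$, the energy and every term on the right converge in $L^1_{\rm loc}$.

Suppose in addition that $w(0)=w_t(0)=0$ and $Lw(0)=0$. Then we may extend $w$ by zero before taking difference quotients. In this case the inequality for $w_t$ can be integrated from $t=0$ with zero initial energy.

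### 4.2 Parabolic regularity on the contact line

The next lemma controls the last term of (11). Put

$$\mathcal Pw=\big((A+\lambda_0)w,\ w_t+\mathcal B'w\big),$$

$$\mathcal W_T=\{w\in L^2(0,T;X):\ w|_\Sigma\in H^1(0,T;H^1(\Sigma)),\ w|_\Sigma(0)=0\}.$$

**Lemma 4.** *For $\lambda_0$ large and $\mathcal O$ small, $\mathcal P:\mathcal W_T\to L^2(0,T;Y)$ is an isomorphism, with inverse bounded independently of $T$. The same holds, uniformly in $s\in[0,1]$, when $c$ is replaced by $sc$.*

*Proof.* By a Neumann series and compactness of $[0,1]$, it suffices to treat one value of $s$, with coefficients frozen at $J_*$. We write $c$ for $sc$, and complexify. The form

$$k_1(w,h)=k(w,\bar h)+\lambda_0\langle w,\bar h\rangle+\int_\Sigma c\,\partial_\tau w\,\bar h$$

is bounded on $V$, because $c$ is a multiplier of $H^{1/2}(\Sigma)$. For $h=w$, the real part of its last term is $-\frac12\int_\Sigma(\partial_\tau c)|w|^2=O(\|w\|_{H^{7/8}}^2)$. So $k_1$ is coercive for large $\lambda_0$.

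*Elliptic problems.* We claim that

$$(A+\lambda_0,\ \text{trace}):X\to H^*\times H^2(\Sigma),\qquad (A+\lambda_0,\ \mathcal B'):X\to Y\tag{13}$$

are isomorphisms. Up to compact terms, which include $D$, these are the Dirichlet problem and a regular oblique derivative problem for $-a:\nabla^2$.

The usual elliptic estimates [13, Chapter 2] extend to our coefficients by freezing. Indeed, $\chi_r(a-a(x_0))\to0$ in $W^{1,4}(S)$, hence as a multiplier of $H^{1/2}$. The corresponding boundary differences tend to zero in the algebra $H^1(\Sigma)$.

Homotopy to the Dirichlet or Neumann Laplacian shows that the index is zero. Restricting to mean-zero functions and taking the quotient by constants change the index by opposite amounts. Coercivity gives injectivity, which proves the claim.

*Reduction to $\Sigma$.* For $y\in H^{1/2}(\Sigma)$, let $w_y\in V$ have trace $y$ and satisfy $k_1(w_y,h)=0$ for all $h\in V$ with zero trace. Define $\Lambda$ by

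$$\int_\Sigma b\,\Lambda y\,\overline{y'}=k_1(w_y,w_{y'}).$$

This is a bounded coercive form on $H^{1/2}(\Sigma)$. So $\Lambda:H^{1/2}\to H^{-1/2}$ is an isomorphism, and

$$|\lambda|\,\|(\lambda+\Lambda)^{-1}\|_{L^2\to L^2}\le C\qquad(\operatorname{Re}\lambda\ge0).$$

For $y\in H^2(\Sigma)$ we have $\Lambda y=\mathcal B'w_y$. By (13), $\Lambda:H^2\to H^1$ is an isomorphism. By interpolation, so is $\Lambda:H^1\to L^2$. Conjugating with $\Lambda$ shows that the resolvent bound also holds on $H^1(\Sigma)$.

Now consider $(A+\lambda_0)w=f$, $\lambda w+\mathcal B'w=g$. Subtracting the solution with source $f$ and zero trace reduces this to an equation for $\lambda+\Lambda$. Thus there is a unique solution, holomorphic in $\lambda$, and

$$\|w\|_X+|\lambda|\|w\|_{H^1(\Sigma)}\le C\|(f,g)\|_Y\qquad(\operatorname{Re}\lambda\ge0).$$

The Laplace transform and the Paley–Wiener theorem give existence and the uniform bound. Uniqueness follows by testing with $w$. ∎

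Applying Lemma 4 to $w-w(0)$ and using (9), we obtain for every strong $w$

$$\|J_w\|_{L^2\mathbb X}\le C\big(\|Lw\|_{L^2Y}+\|N_1(w)\|_{L^2}+T^{1/2}\|w(0)\|_X\big).\tag{14}$$

### 4.3 Solvability

**Proposition 5.** *Let $T\le1$, $\mathbf w=(w_0,w_1,w_2)\in\mathbb X$, and $y\in\mathcal Z$ with $y(0)=\mathcal F'(J(0))\mathbf w$. There is a unique strong $w$ with $Lw=y$, $w(0)=w_0$ and $w_t(0)=w_1$. It satisfies*

$$\operatorname*{ess\,sup}N_1(w)\le C(|\mathbf w|+\|y\|_{\mathcal Z}),\qquad \|J_w\|_{L^2\mathbb X}\le C\|y\|_{L^2Y}+CT^{1/2}(|\mathbf w|+\|y\|_{\mathcal Z}).\tag{15}$$

*Proof.* **Step 1: a priori bound.** For large $\lambda_1$, the quantity $\mathcal E(w_t)+\lambda_1(\|w_t\|_H^2+\|w\|_V^2)$ is comparable to $N_1(w)^2$. By (11) and (12), its derivative is at most $C(|J_w|^2+\|y_t\|_{Y_0}^2)$. Integrate, use (14) on $(0,t)$, and apply Gronwall's inequality. This gives

$$\operatorname*{ess\,sup}N_1(w)\le C(n_0+\|w_0\|_X+\|y\|_{\mathcal Z}),\qquad n_0=\operatorname*{ess\,liminf}_{t\downarrow0}N_1(w).\tag{16}$$

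By §4.1, we may replace $n_0$ by zero when $\mathbf w=0$. This proves uniqueness. Together with (14), it proves (15) for $\mathbf w=0$. These bounds hold uniformly for the operators $L^s$ obtained by replacing $c$ by $sc$.

**Step 2: existence for $L^0$ when $\mathbf w=0$.** Solve (10), with $c=0$ and zero initial data, in an increasing sequence of finite-dimensional subspaces whose union is dense in $V$. Since $y(0)=0$, the Galerkin solutions have $w_{tt}(0)=0$.

Differentiate their equation in time and test with $w_{tt}$. The coefficients $M,P,\Gamma,k,b$ are $H^2$ in time. Antisymmetry removes $\langle\Gamma w_{tt},w_{tt}\rangle$. Write

$$\dot k(w,w_{tt})=\tfrac d{dt}\dot k(w,w_t)-\ddot k(w,w_t)-\dot k(w_t,w_t),$$

and absorb the remaining occurrences of $w_{tt}|_\Sigma$ into $\int_\Sigma bw_{tt}^2$. Gronwall's inequality bounds $N_1(w)$ independently of the dimension. A weak limit solves (10) and has $N_1(w)\in L^\infty$.

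By (9), this limit is a weak solution of $\mathcal Pw=\tilde y$ for some $\tilde y\in L^2Y$. Lemma 4 provides a solution in $\mathcal W_T$. Testing their difference with itself shows that they coincide. So $w$ is strong.

**Step 3: passage to $L^1=L$.** The operator $L^s-L^{s'}$ equals $(s-s')(0,(c/b)\partial_\tau)$. For strong $w$ with $w(0)=0$,

$$\|(0,(c/b)\partial_\tau w)\|_{\mathcal Z}\le C\|J_w\|_{L^2\mathbb X},$$

and this term vanishes at $t=0$. By the uniform bound of Step 1, a contraction argument carries solvability from $s'$ to $s$ whenever $|s-s'|$ is less than a fixed constant. Finitely many steps reach $s=1$.

**Step 4: general $\mathbf w$.** First let $\mathbf w\in X^3$, and put $p=w_0+tw_1+\frac12t^2w_2$. Solve $Lz=y-Lp$ with zero data. By (16) on short intervals, $N_1(z)\to0$ essentially as $t\downarrow0$. Hence $w=p+z$ has $n_0\le C|\mathbf w|$, and (15) follows from (16) and (14).

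Finally, $X^3$ is dense in $\mathbb X$. Approximate $\mathbf w$ by $\mathbf w^n\in X^3$, replace $y$ by $y+\mathcal F'(J(0))(\mathbf w^n-\mathbf w)$, and pass to the limit using (15). ∎

## 5. Proof of Theorem A

Let $J_0$ lie in the ball concentric with $\mathcal O$ of half the radius. We may assume that the first three derivatives of $\mathcal F$ are bounded on $\mathcal O$. Constants may depend on an upper bound for $r$.

Let $\mathcal S$ be the set of $\eta$ such that

$$J_\eta\in H^2(0,T;\mathbb X),\qquad J_\eta(0)=J_0,\qquad J_\eta'(0)=J_1,\qquad \|J_\eta''\|_{L^2\mathbb X}\le r.$$

For small $T$, its members satisfy $J_\eta(t)\in\mathcal O$ and $|J_\eta'|\le2r$. By weak compactness, $\mathcal S$ is complete for the distance $\|J_{\eta^1}'-J_{\eta^2}'\|_{L^2\mathbb X}$.

It is also nonempty for small $T$. Apply Proposition 5 with coefficient path $J\equiv0$, datum $\mathbf w=J_2$ and constant source $\mathcal F'(0)J_2$. Then integrate the solution twice in time, starting from $(\eta_0,\eta_1)$.

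For $\eta\in\mathcal S$, write $J=J_\eta$ and solve

$$\mathcal F'(J)J_w=-\mathcal F''(J)[J',J'],\qquad \mathbf w=J_2.\tag{17}$$

Condition (2) supplies the compatibility needed in Proposition 5. The source is bounded by $CT^{1/2}r$ in $L^2Y$ and by $Cr$ in $H^1Y$. Hence

$$\|J_w\|_{L^2\mathbb X}\le CT^{1/2}r,\qquad N_1(w)\le Cr.$$

Define $\tilde\eta$ by $\tilde\eta_{tt}=w$, with initial values $(\eta_0,\eta_1)$. For small $T$ we have $\tilde\eta\in\mathcal S$.

Let $\eta^1,\eta^2\in\mathcal S$ have jets $J^1,J^2$ and distance $r_{12}$. Put $z=\tilde\eta^1_t-\tilde\eta^2_t$ and $y=\mathcal F'(J^1)J_z$. Both $J_z$ and $y$ vanish initially. By (17),

$$y_t=\mathcal F''(J^1)[J^{1\prime},J_z]-\big(\mathcal F'(J^1)-\mathcal F'(J^2)\big)J_{w^2}-\mathcal F''(J^1)[J^{1\prime},J^{1\prime}]+\mathcal F''(J^2)[J^{2\prime},J^{2\prime}].$$

Since $\sup|J^1-J^2|\le r_{12}$, we get $\|y_t\|_{L^2Y}\le C(r_{12}+\|J_z\|_{L^2\mathbb X})$. Then (15) gives

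$$\|J_z\|_{L^2\mathbb X}\le CT^{1/2}\big(r_{12}+\|J_z\|_{L^2\mathbb X}\big).$$

Thus $\eta\mapsto\tilde\eta$ is a contraction for small $T$. At its fixed point, (17) says that $\partial_t^2\mathcal F(J)=0$. By (2), $\mathcal F(J)=0$. The bounds on $w$ give (3).

For any two solutions, $z=\eta_t^1-\eta_t^2$ satisfies

$$\mathcal F'(J^1)J_z=-\big(\mathcal F'(J^1)-\mathcal F'(J^2)\big)J^{2\prime}.$$

The same use of (15) gives, for small $T$,

$$\|J_z\|_{L^2\mathbb X}\le C\big(|J^1(0)-J^2(0)|+|J^{1\prime}(0)-J^{2\prime}(0)|\big).$$

This is the Lipschitz estimate. Since $M$ is invertible, $(\eta_0,\eta_1)$ determines $J(0)$ and $J'(0)$. Uniqueness follows for short times, and then on the whole interval by continuity of $J$ and $J'$. ∎

## 6. Exponential decay of the linearized flow

Now let the reference configuration be an equilibrium, so that $\mathcal F(0)=0$. At $J=0$, the quantities $P,\Gamma,D,c$ vanish. Also $b\mathcal B'w=j(\cos\theta)'[w]$, so (8) shows that $k=k_0$.

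Since $\mu\cdot n=1$ on $S$, the function $w$ is the normal displacement. The usual second variation formula gives $a=I$ and $q=\partial_nG-|\mathrm{II}_S|^2$. It also shows that $q_\Sigma$ is a linear combination of the normal curvatures of $S$ and $W$ in the directions perpendicular to $\Sigma$.

Give $V\times H$ the squared norm $k_0(u,\bar u)+\langle M_0v,\bar v\rangle$. Define $\mathcal A(u,v)=(v,f)$ whenever $u,v\in V$, $f\in H$, and

$$\langle M_0f,h\rangle+k_0(u,h)+\int_\Sigma bvh=0\qquad\text{for all }h\in V.$$

By Lax–Milgram, $\mathcal A$ is maximal dissipative, with dissipation $\int_\Sigma b|v|^2$. Its domain embeds in $H^2\times H^1$, so its resolvent is compact.

We need a Rellich identity. Let $O$ be $S$ or $\Omega$, let $Z$ be a smooth real vector field on $O$, and put $\widehat Zw=Z\cdot\nabla w+\frac12(\operatorname{div}Z)w$. For $w\in H^2(O)$, integration by parts gives

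$$\operatorname{Re}\int_O\nabla\bar w\cdot\nabla\widehat Zw=\operatorname{Re}\int_O\Big(\nabla\bar w\cdot\nabla_{\nabla w}Z+\tfrac12w\,\nabla\bar w\cdot\nabla\operatorname{div}Z\Big)+\frac12\int_{\partial O}(Z\cdot n_O)|\nabla w|^2,\tag{18}$$

where $n_O$ is the outward normal or conormal.

**Proposition 6.** *Under (H1)–(H3), $\|e^{t\mathcal A}\|\to0$ exponentially.*

*Proof.* By the Gearhart–Prüss theorem [19], it suffices to show that the resolvent exists and is bounded on $i\mathbb R$.

An eigenvector with eigenvalue $i\omega$ has $v=i\omega u$ and $v|_\Sigma=0$. Hypotheses (H1) and (H3) exclude such eigenvectors. So the resolvent exists on $i\mathbb R$.

Suppose it is unbounded. Then, along a sequence whose index we suppress,

$$|\omega|\to\infty,\qquad \|(u,v)\|=1,\qquad (i\omega-\mathcal A)(u,v)=(f_1,f_2)\to0.$$

**Step 1: lower-order terms vanish.** The dissipation identity gives $v\to0$ in $L^2(\Sigma)$. Since $i\omega u=v+f_1$, we have $u\rightharpoonup0$ in $V$. Thus $u\to0$ in $L^2(S)$ and in $L^2(\Sigma)$.

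Let $\psi$ be the mean-zero representative of $M_0f_2$. Let $\phi=\phi_v\in H^2(\Omega)$, with its additive constant chosen so that

$$i\omega\phi-\Delta_Su+qu=\psi\ \text{ on }S,\qquad \partial_\nu u=-q_\Sigma u-bv\ \text{ on }\Sigma.\tag{19}$$

In particular $\partial_\nu u\to0$ in $L^2(\Sigma)$. Testing (19) with $\bar u$ gives

$$k_0(u,\bar u)-\langle M_0v,\bar v\rangle\to0.\tag{20}$$

Testing (19) with fixed functions shows that $\phi|_S\to0$ in $(H^1(S))'$. Hence $\phi$ is bounded in $H^1(\Omega)$. Any weak limit is harmonic, vanishes on $S$, and has zero Neumann data on $W$, so it is zero. Therefore $\phi\to0$ in $L^2(\Omega)$ and in $L^2(\partial\Omega)$. By Caccioppoli's inequality, $\nabla\phi\to0$ in $L^2$ outside every neighborhood of $S$.

**Step 2: extension of the multiplier.** Extend the field $Z$ of (H2) to $\overline\Omega$ so that, on $S$,

$$n\cdot\partial_nZ=0,\qquad \xi\cdot\partial_nZ=-n\cdot\partial_\xi Z\quad\text{for all tangent }\xi.$$

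Then $\operatorname{div}Z=\operatorname{div}_SZ$ on $S$, and the symmetric part of $DZ$ is nonnegative there.

On $\Sigma$ we have $Z\cdot n_W=(Z\cdot\nu)\sin\theta_s>0$. This holds for every $\theta_s\in(0,\pi)$. After cutting $Z$ off outside a thin neighborhood of $S$, we have $Z\cdot n\ge0$ on all of $W$. Put

$$I_W=\int_W(Z\cdot n)|\nabla\phi|^2,\qquad I_\Sigma=\int_\Sigma(Z\cdot\nu)|\nabla u|^2 .$$

**Step 3: the multiplier estimate.** Multiply (19) by $\widehat Z\bar u$, integrate over $S$, and take real parts. The terms containing $qu$ and $\psi$ tend to zero.

By (18) on $S$, hypothesis (H2), and $\partial_\nu u\to0$,

$$\operatorname{Re}\int_S(-\Delta_Su)\widehat Z\bar u\ge\|\nabla u\|_2^2+\tfrac14I_\Sigma-o(1).$$

For the remaining term, use $i\omega u=v+f_1$ and integrate by parts on $S$:

$$\operatorname{Re}\int_Si\omega\phi\,\widehat Z\bar u=-\operatorname{Re}\int_S\phi\,\widehat Z\bar v+o(1)=\operatorname{Re}\int_S\bar v\,\widehat Z\phi-\operatorname{Re}\int_\Sigma(Z\cdot\nu)\phi\bar v+o(1).$$

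The first integral on the right equals $\int_\Omega\nabla\bar\phi\cdot\nabla\widehat Z\phi$. By (18) on $\Omega$ and Steps 1 and 2, its real part is at least $\frac12I_W-o(1)$.

The trace theorem on $W$ near $\Sigma$ gives $\|\phi\|_{L^2(\Sigma)}^2\le CI_W+o(1)$. Since $v\to0$ in $L^2(\Sigma)$, the second integral has modulus at most $\frac14I_W+o(1)$.

Altogether,

$$\|\nabla u\|_2^2+\tfrac14I_\Sigma+\tfrac14I_W\le o(1).$$

So $u\to0$ in $V$. By (20), $v\to0$ in $H$. This contradicts $\|(u,v)\|=1$. ∎

## 7. Proof of Theorem B

**The compatible data.** Regard (2) as three equations in $Y$. Their derivative at zero with respect to $(\eta_0,\eta_1,\eta_2)\in X^3$ is triangular, with diagonal entries $(\mathcal K'(0),\mathcal B'(0)):X\to Y$. This operator has index zero, as in (13), and is injective by (H1). The implicit function theorem gives the asserted manifold.

**The bootstrap.** Take $J_*=0$. Theorem A gives a uniform existence time $T_0$ for small data. For a solution on $[0,T]$ with $T\ge T_0$, define

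$$B(T)=\sup\big\{\|J\|_{H^2(I;\mathbb X)}:\ I\subset[0,T]\text{ is an interval of length }T_0/2\big\}.$$

This function is continuous, and $B(T_0)\le C\varepsilon$. We show that

$$B(T)\le C_1\varepsilon\quad\Longrightarrow\quad B(T)\le\tfrac12C_1\varepsilon,\tag{21}$$

if $C_1$ is large and then $\varepsilon$ is small. Below, $C$ is independent of $C_1$, $\varepsilon$ and $T$.

Assume $B(T)\le C_1\varepsilon$. Then $\zeta(t):=|J(t)|+|J'(t)|\le CC_1\varepsilon$. By (H1), $\mathcal E(w)$ is comparable to $N_0(w)^2$.

**Step 1: decay of a low norm.** Let $L_0w=\mathcal F'(0)J_w$. Choose $T_1$ with $\|e^{T_1\mathcal A}\|\le1/4$. For strong $w$ and $0\le t-s\le T_1$,

$$\big\|(w,w_t)(t)-e^{(t-s)\mathcal A}(w,w_t)(s)\big\|\le C\|L_0w\|_{L^2(s,t;Y_0)}.$$

To see this, approximate $(w,w_t)(s)$ by elements of the domain of $\mathcal A$. Subtract the corresponding orbits from $w$, and test (10) for the difference with its time derivative.

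Choose $0<\gamma<1/2$ with $e^{\gamma T_1}\le2$. Use the last inequality with $s=\max(0,t-T_1)$, multiply by $e^{\gamma t}$, and take $L^2$ norms. This gives

$$\|e^{\gamma t}N_0(w)\|_{L^2(0,T)}\le C\big(N_0(w)(0)+\|e^{\gamma t}L_0w\|_{L^2Y_0}\big).\tag{22}$$

Since $L_0\eta=\mathcal F'(0)J-\mathcal F(J)$,

$$\|L_0\eta\|_Y+\|L_0\eta_t\|_Y\le C\zeta|J|.$$

Apply (22) to $\eta$ and $\eta_t$. Then apply Lemma 4, with coefficients frozen at zero, to $e^{\gamma t}(\eta-e^{-t}\eta_0)$. We obtain

$$\|e^{\gamma t}J\|_{L^2\mathbb X}\le C\varepsilon+C(\gamma+C_1\varepsilon)\|e^{\gamma t}J\|_{L^2\mathbb X},$$

with $C$ independent of small $\gamma$. Fix $\gamma$ small. For small $\varepsilon$ it follows that $\|e^{\gamma t}J\|_{L^2(0,T;\mathbb X)}\le C\varepsilon$.

On intervals $I$ of length $T_0/2$, the Gagliardo–Nirenberg inequality gives $\sup_I\zeta\le C\|J\|_{L^2(I)}^{1/4}\|J\|_{H^2(I)}^{3/4}$. Therefore

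$$\zeta(t)\le CC_1^{3/4}\varepsilon e^{-\gamma t/4}.\tag{23}$$

**Step 2: boundedness of the top energy.** The function $\eta_{tt}$ is strong, and $L\eta_{tt}=-\mathcal F''(J)[J',J']$. So (11) applies to $\eta_{ttt}$, with

$$L\eta_{ttt}=-3\mathcal F''(J)[J',J'']-\mathcal F'''(J)[J',J',J'].$$

We have $\|c\|_\infty\le C\zeta$, because $c$ vanishes at equilibrium. Also $N_0(\eta_{ttt})+\|\eta_{ttt}\|_{H^1(\Sigma)}\le C|J''|$. Hence

$$\frac d{dt}\mathcal E(\eta_{ttt})\le C\zeta\,(|J''|^2+\zeta^2).$$

By (3), the energy is at most $C\varepsilon^2$ almost everywhere on $(0,T_0)$. Integrate from such a time, using (23) and the bootstrap bound on successive intervals. For almost every $t\le T$,

$$N_0(\eta_{ttt})(t)^2\le C\varepsilon^2+C(C_1\varepsilon)^3.\tag{24}$$

**Step 3: recovery of the full norm.** For $T_0\le t\le T$, apply (14) on $[t-T_0,t]$ to $\chi\eta_{tt}$. Here $\chi$ is a time cutoff that vanishes near the left endpoint and equals $1$ on the second half. We have

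$$\|L(\chi\eta_{tt})\|_Y\le C\zeta,\qquad N_1(\chi\eta_{tt})\le C\big(\zeta+N_0(\eta_{ttt})\big).$$

Together with (23), (24) and the bound on $B(T_0)$, this gives

$$B(T)\le C(1+C_1^{3/4})\varepsilon+C(C_1\varepsilon)^{3/2}.$$

This proves (21). By continuity, $B(T)\le C_1\varepsilon$ throughout the interval of existence.

**Step 4: continuation.** Suppose the maximal existence time $T_*$ is finite. By the bound on $B$, there is $t\in(T_*-T_0/2,T_*)$ at which the time derivatives form a compatible datum of size at most $CC_1\varepsilon$. Theorem A gives a solution on $[t,t+T_0]$. By uniqueness it extends the original solution past $T_*$, a contradiction.

So the solution is global. Estimates (23) and (7) give the asserted decay with $\gamma_0=\gamma/4$. ∎

## 8. Proof of Theorem C

**(a)** The field $Z=x$ satisfies (H2). We have $q=\mathrm g$. Under the additional assumption on the wall, $q_\Sigma=0$, so (H1) follows from Poincaré's inequality.

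Let $u$ be a real mode as in (H3). Then $u\in H^2(S)$, and both $u$ and $\nabla u$ vanish on $\Sigma$. With a suitable constant in $\phi=\phi_u$,

$$-\Delta u+\mathrm gu=\omega^2\phi\quad\text{on }S.$$

Multiply by $x\cdot\nabla u+\frac{d-1}2u$ and integrate. By (18), the left side gives $\int_S|\nabla u|^2$. Integration by parts on $S$, followed by (18) on $\Omega$, gives for the right side

$$-\omega^2\int_S\Big(x\cdot\nabla\phi+\frac{d-1}2\phi\Big)\partial_n\phi=-\frac{\omega^2}2\Big(\int_\Omega|\nabla\phi|^2+\int_W(x\cdot n)|\nabla\phi|^2\Big)\le0 .$$

Hence $u=0$, which proves (H3).

**(b)** For each $\theta=\theta_s\in(0,\pi)$, the capillary problem on $\mathcal D$ has a unique smooth solution $h_\theta$ with the prescribed mean. It is radial, and its oscillation is at most the radius of $\mathcal D$ [7, Chapter 2]. So its graph lies in the vertical part of the vessel.

Use vertical displacements to identify $V$ and $H$ with fixed spaces on $\mathcal D$. Then

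$$k_\theta(u,u)=\int_{\mathcal D}\big(a_\theta\nabla u\cdot\nabla u+\mathrm gu^2\big),$$

where $a_\theta$ is the Hessian of $\sqrt{1+|p|^2}$ at $p=\nabla h_\theta$. This proves (H1).

Let $s$ be arclength along a meridian and $r(s)$ the distance to the axis. The smooth field $Z=r(s)\partial_s$ satisfies $\nabla Z=r'(s)I$, and $r'>0$ on a graph. A multiple of $Z$ therefore satisfies (H2).

It remains to prove (H3). By the analytic implicit function theorem, $h_\theta\in C^{2,\alpha}(\overline{\mathcal D})$ is real analytic in $\theta$. So is $k_\theta$. Pulling back the Neumann problem by a vertical map affine in $h_\theta$ shows that the Neumann-to-Dirichlet map $M_\theta$ is analytic too.

Let $V_0=\{u\in V:u|_\Sigma=0\}$. Consider the pinned eigenvalue problem

$$k_\theta(u,h)=\lambda\langle M_\theta u,h\rangle\quad\text{for all }h\in V_0,\qquad u\in V_0.$$

By Rellich's perturbation theorem [20, Chapter VII], its eigenvalues near any point $(\theta,\lambda)$ form finitely many analytic branches. Differentiating the Rayleigh quotient gives $|\lambda'|\le C\lambda$ on compact intervals of angles. So no branch reaches zero or infinity, and each continues analytically to all of $(0,\pi)$. There are countably many such branches $\lambda_i(\theta)$.

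If (H3) fails at $\theta$, then for some $i$ the operator

$$T_i(\theta)=k_\theta-\lambda_i(\theta)M_\theta:\ V_0\to V'$$

has a nontrivial kernel. The operators $T_i^*T_i$ form an analytic family, and each is a compact perturbation of a coercive operator.

At $\theta=\pi/2$, the meniscus is flat and the liquid domain is convex. Part (a), with the origin at the center of $S$, shows that $T_i^*T_i$ is invertible there. By the analytic Fredholm theorem, it is invertible outside a discrete subset of $(0,\pi)$. The union of these subsets over $i$ is at most countable. ∎

## References

1. T. Alazard, *Stabilization of the water-wave equations with surface tension*, Ann. PDE 3 (2017).
2. T. Alazard, N. Burq, C. Zuily, *Cauchy theory for the gravity water waves system with non-localized initial data*, Ann. Inst. H. Poincaré Anal. Non Linéaire 33 (2016).
3. C. Amrouche, C. Bernardi, M. Dauge, V. Girault, *Vector potentials in three-dimensional non-smooth domains*, Math. Methods Appl. Sci. 21 (1998).
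4. K. Beyer, M. Günther, *On the Cauchy problem for a capillary drop I*, Math. Methods Appl. Sci. 21 (1998).
5. C. Dafermos, W. Hrusa, *Energy methods for quasilinear hyperbolic initial-boundary value problems*, Arch. Ration. Mech. Anal. 87 (1985).
6. Q. Ding, J.-C. Zhao, *Stabilization of gravity-capillary water waves with constant vorticity*, arXiv:2611.02570.
7. R. Finn, *Equilibrium Capillary Surfaces*, Springer, 1986.
8. Y. Guo, I. Tice, *Stability of contact lines in fluids: 2D Navier–Stokes flow*, J. Eur. Math. Soc. 26 (2024).
9. Y. Guo, I. Tice, L. Wu, X. Yang, Y. Zheng, *Global well-posedness of contact lines: 2D Navier–Stokes flow*, preprint.
10. Y. Guo, I. Tice, X. Yang, *Asymptotic stability of capillary surfaces in three dimensions*, arXiv:2611.40143.
11. L. M. Hocking, *The damping of capillary-gravity waves at a rigid boundary*, J. Fluid Mech. 179 (1987).
12. J. Huang, S. Li, C. Wang, *Local well-posedness for compressible capillary-gravity water waves with acute contact angles*, arXiv:2608.16007.
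13. J.-L. Lions, E. Magenes, *Non-Homogeneous Boundary Value Problems and Applications I*, Springer, 1972.
14. V. Maz'ya, *Sobolev Spaces*, 2nd ed., Springer, 2011.
15. M. Ming, C. Wang, *Water-waves problem with surface tension in a corner domain II: the local well-posedness*, Comm. Pure Appl. Math. 74 (2021).
16. M. Ming, C. Wang, *Local well-posedness of the capillary-gravity water waves with acute contact angles*, Arch. Ration. Mech. Anal. (2024); arXiv:2112.14001.
17. W. Ren, W. E, *Boundary conditions for the moving contact line problem*, Phys. Fluids 19 (2007).
18. T. de Poyferré, *A priori estimates for water waves with emerging bottom*, Arch. Ration. Mech. Anal. 232 (2019).
19. J. Prüss, *On the spectrum of $C_0$-semigroups*, Trans. Amer. Math. Soc. 284 (1984).
20. T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.
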